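\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Isom}{\mathrm{Isom}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\PSO}{\mathbf{PSO}_{7,1}(\mathbb{R})}
\newcommand{\Spin}{\mathbf{Spin}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\title[Trialitarian lattices are locally superrigid]{Arithmetic trialitarian hyperbolic lattices are locally superrigid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every trialitarian arithmetic lattice in $\PSO$, congruence or not, has vanishing first cohomology with coefficients in every nontrivial irreducible finite-dimensional representation of $\PSO$. These lattices therefore satisfy a local form of superrigidity. In particular, there are closed hyperbolic $7$-manifolds none of whose finite covers can be deformed as a flat conformal or as a real projective manifold.
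\end{abstract}

\maketitle

\section{Introduction}

Write $G$ for the group of orientation-preserving isometries of hyperbolic space $\HH^n$, and let $\Gamma<G$ be a lattice. Suppose that $\rho\colon G\to L$ is a continuous homomorphism to a Lie group, and let $Z$ be the centraliser of $\rho(G)$ in $L$. We call a homomorphism $\Gamma\to L$ \emph{standard} if it is conjugate to $\gamma\mapsto\rho(\gamma)z(\gamma)$ for some homomorphism $z\colon\Gamma\to Z$. We say that $\Gamma$ is \emph{locally superrigid} if, for all $L$ and $\rho$, every homomorphism sufficiently close to $\rho|_\Gamma$ is standard.

Since the work of Weil \cite{Weil}, questions of this kind have been studied through the groups $H^1(\Gamma,V)$, where $V$ is a finite-dimensional representation of $G$. Raghunathan \cite{Rag} proved that, for cocompact lattices in simple Lie groups, these groups vanish for all nontrivial irreducible $V$, apart from exceptions in real and complex hyperbolic geometry. In the real case the exceptions are the spaces of harmonic polynomials on $\R^{n,1}$. Millson \cite{Mil} showed that they all occur for arithmetic lattices of simplest type, and Johnson and Millson \cite{JM} used bending to deform suitable finite-index subgroups of these lattices in $\mathbf{SO}_{n+1,1}(\R)$ and in $\mathbf{PGL}_{n+1}(\R)$. Both constructions rely on totally geodesic hypersurfaces, as does the theorem of Bergeron, Haglund and Wise \cite{BHW} that the geometrically finite subgroups of such lattices are separable.

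It is a basic problem to decide how much of this picture survives for the \emph{trialitarian} lattices of $\HH^7$, which come from algebraic groups of type ${}^6D_4$. Bogachev, Slavich and Sun \cite{BSS} proved that these lattices have non-separable finitely generated subgroups, so that in this respect they resemble the other arithmetic lattices of dimension at least $4$. In the opposite direction, Bergeron and Clozel \cite{BC13,BC17} proved that their congruence subgroups have first Betti number zero. That proof uses automorphic forms and gives no information on the other subgroups of finite index.

We show that trialitarian lattices have a rigidity which cannot be removed by passing to any subgroup of finite index.

\begin{theorem}\label{main}
Every arithmetic trialitarian lattice in $\PSO$ is locally superrigid.
\end{theorem}

A finite-index subgroup of a trialitarian lattice is again trialitarian. Hence Theorem~\ref{main} has the following consequence.

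\begin{corollary}\label{cor}
Let $M$ be a trialitarian hyperbolic $7$-manifold and let $M'$ be any finite cover of $M$. The holonomy of $M'$ is locally rigid in $\mathbf{SO}_{8,1}(\R)$, $\mathbf{SO}_{7,2}(\R)$, $\mathrm{SU}(7,1)$ and $\mathbf{PGL}_8(\R)$. In particular, the hyperbolic structure of $M'$ has no nontrivial small deformation as a flat conformal structure or as a real projective structure.
\end{corollary}

We know of no earlier example in dimension greater than $3$ of a closed hyperbolic manifold with this property. Theorem~\ref{main} is deduced from the first part of the next result.

\begin{theorem}\label{vanishing}
Let $\Gamma<\PSO$ be a trialitarian lattice, and let $V$ range over the irreducible finite-dimensional complex representations of the Lie group $\PSO$.
\begin{enumerate}
\item[\textnormal{(i)}] If $V$ is nontrivial, then $H^1(\Gamma,V)=0$.
\item[\textnormal{(ii)}] If the highest weight of $V$ is not fixed by triality, then $H^p(\Gamma,V)=0$ for all $p$. For example, $H^*(\Gamma,\R^{7,1})=0$.
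\item[\textnormal{(iii)}] Let $W$ be an arbitrary finite-dimensional complex representation of $\Gamma$. Only finitely many $V$ satisfy $H^1(\Gamma',V\otimes W)\neq0$ for some finite-index subgroup $\Gamma'<\Gamma$.
\end{enumerate}
\end{theorem}

The analogues of (i) and (iii) are false for lattices of simplest type, by \cite{Mil}. Theorem~\ref{general} below gives a more precise statement, which also covers spin representations and Galois conjugate representations.

The idea of the proof is short. Vanishing of cohomology is preserved when a field automorphism of $\C$ is applied to the coefficients. For a trialitarian lattice, such an automorphism can turn the standard representation, which is one of Raghunathan's exceptions, into a half-spin representation, which is not. Conjugating the coefficients in order to restrict their highest weight is a known device in the theory of automorphic forms, and we borrow it from Clozel's purity lemma \cite{Clo}. The analytic ingredient is the Bochner formula of Matsushima and Murakami \cite{MM}. Its consequences for $W=\C$ are classical \cite{Rag,VZ}; we include the computation because part (iii) needs a quantitative form.

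Our method does not reach the trivial representation, which is fixed by all field automorphisms. We therefore do not decide whether a trialitarian lattice has a finite-index subgroup with positive first Betti number, whether its congruence kernel is infinite, or whether its geometrically finite subgroups are separable.

\section{Trialitarian lattices and their representations}\label{sec:reps}

In this section we fix notation and describe how automorphisms of $\C$ act on the representations of a trialitarian group.

We identify $\PSO$ with the identity component of $\mathbf{SO}_{7,1}(\R)$. Let $k\subset\R$ be a totally real number field of degree $d$. Let $\mathbf G$ be a simply connected $k$-group of type ${}^6D_4$ such that $\mathbf G(\R)\cong\Spin_{7,1}(\R)$ and such that $\mathbf G^\tau(\R)$ is compact for each embedding $\tau\colon k\to\R$ other than the identity. Put $\mathbf H=\mathrm{Res}_{k/\Q}\mathbf G$, so that
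\[
\mathbf H(\R)=\prod_\tau\mathbf G^\tau(\R)\cong\Spin_{7,1}(\R)\times\Spin_8(\R)^{d-1},
\qquad
\mathbf H(\C)\cong\Spin_8(\C)^d .
\]
Let $\pi\colon\mathbf H(\R)\to\PSO$ be the natural map. A lattice $\Gamma<\PSO$ is \emph{trialitarian} if, for some such $\mathbf G$, a conjugate of $\Gamma$ is commensurable with the image under $\pi$ of an arithmetic subgroup of $\mathbf H(\Q)$. Central isogenies preserve arithmeticity, so this agrees with the definition by adjoint groups in \cite[Section~2]{BSS}. These lattices exist and are cocompact; see \cite{BC13,BSS}.

By Selberg's lemma, after conjugating $\Gamma$ we can find a torsion-free arithmetic group $\Lambda<\mathbf H(\Q)$ such that $\pi(\Lambda)$ has finite index in $\Gamma$. The kernel of $\pi$ is compact, so $\pi$ is injective on $\Lambda$. Thus $\Lambda\backslash\HH^7$ is a closed manifold with fundamental group $\Lambda$.

Number the nodes of the diagram $D_4$ from $0$ to $3$, with $0$ the central node, and take as fundamental weights
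\begin{gather*}
\omega_0=(1,1,0,0),\qquad \omega_1=(1,0,0,0),\\
\omega_2=\tfrac12(1,1,1,-1),\qquad \omega_3=\tfrac12(1,1,1,1).
\end{gather*}
For $\Spin_{7,1}(\R)$ we choose the numbering so that $\omega_1$ is the highest weight of $\R^{7,1}\otimes\C$. For the compact factors the three outer nodes are numbered arbitrarily. Given a tuple $a=(a_0,a_1,a_2,a_3)$ of nonnegative integers, let $V_a$ be the irreducible representation with highest weight $\sum a_i\omega_i=(\lambda_1,\lambda_2,\lambda_3,\lambda_4)$. Explicitly,
\begin{equation}\label{eq:coordinates}
\lambda_1=a_1+\lambda_2,\qquad
\lambda_2=a_0+\lambda_3,\qquad
\lambda_3=\frac{a_2+a_3}{2},\qquad
\lambda_4=\frac{a_3-a_2}{2}.
\end{equation}

The irreducible algebraic representations of $\mathbf H(\C)$ are the tensor products
\begin{equation}\label{eq:tensor}
E=\bigotimes_\tau V_{a^\tau}.
\end{equation}
Since $\mathbf H(\R)$ is connected and $\mathbf H(\C)$ is simply connected, every irreducible continuous finite-dimensional complex representation of $\mathbf H(\R)$ has this form. We call $V_{a^{\mathrm{id}}}$ the \emph{geometric factor} of $E$. The other factors are unitary as representations of $\Lambda$, because they come from compact groups.

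Let $\sigma\in\Aut(\C)$ be a field automorphism. If $W$ is a finite-dimensional complex representation of an abstract group $\Lambda$, we obtain a representation $W^\sigma$ by choosing a basis and applying $\sigma$ to all matrix entries. This operation commutes with tensor products. Applying $\sigma$ to the coordinates of a cochain gives an additive isomorphism between the cochain complexes of $W$ and $W^\sigma$. Therefore
\begin{equation}\label{eq:galois}
H^p(\Lambda,W)=0\quad\Longleftrightarrow\quad H^p(\Lambda,W^\sigma)=0 .
\end{equation}

If $r\colon\mathbf H(\C)\to\mathbf{GL}(E)$ is algebraic, then so is $h\mapsto\sigma\bigl(r(\sigma^{-1}h)\bigr)$. We denote this representation by $E^\sigma$ as well. The two meanings agree on $\mathbf H(\Q)$, whose points are fixed by $\sigma$.

The following proposition is where triality enters the proof.

\begin{proposition}\label{prop:permute}
Let $\tau\colon k\to\R$ be an embedding and let $(i,j,l)$ be a permutation of $(1,2,3)$. There exists $\sigma\in\Aut(\C)$ such that, for every $E$ as in \eqref{eq:tensor}, the representation $E^\sigma$ is irreducible and its geometric factor is $V_b$, where
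\[
b=(a^\tau_0,\,a^\tau_i,\,a^\tau_j,\,a^\tau_l).
\]
\end{proposition}

\begin{proof}
Recall the definition of the action of $\Aut(\C)$ on the Dynkin diagram $\mathcal D$ of $\mathbf H$ \cite[\S2.3]{Tits}. Fix a maximal torus and a Borel subgroup $T\subset B$ of $\mathbf H(\C)$. An automorphism $\sigma$ carries characters of $T$ to characters of $\sigma(T)$. One returns to $T$ by an inner automorphism that takes $(\sigma(T),\sigma(B))$ to $(T,B)$. The resulting map $\chi\mapsto\sigma*\chi$ permutes the simple roots, and it permutes the fundamental weights in the same way.

The map $\sigma$ takes invariant subspaces of $E$ to invariant subspaces of $E^\sigma$, so $E^\sigma$ is irreducible. It also takes the $B$-stable line of $E$ to the $\sigma(B)$-stable line of $E^\sigma$. Hence, if $\chi$ is the highest weight of $E$, then $\sigma*\chi$ is the highest weight of $E^\sigma$.

The diagram $\mathcal D$ is a disjoint union of copies $\mathcal D_\tau$ of $D_4$, and $\sigma$ takes $\mathcal D_\tau$ to $\mathcal D_{\sigma\circ\tau}$. Every automorphism of $\overline\Q$ extends to $\C$, so the components are permuted transitively. To say that $\mathbf G$ has type ${}^6D_4$ is to say that the stabiliser $\Aut(\C/k)$ of $\mathcal D_{\mathrm{id}}$ induces all six symmetries of that component. Consequently every isomorphism of diagrams $\mathcal D_\tau\to\mathcal D_{\mathrm{id}}$ is induced by some $\sigma$. We take the one that sends the nodes $0,i,j,l$ to $0,1,2,3$.
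\end{proof}

\section{Harmonic forms}

In this section we prove a vanishing result that holds on any closed hyperbolic $7$-manifold. For a tuple $a$ as above and $0\le p\le3$, put
\[
c_p(a)=c_{7-p}(a)=\lambda_4^2+\sum_{p<m\le3}\lambda_m .
\]
By \eqref{eq:coordinates},
\begin{equation}\label{eq:gaps}
c_0(a)\ge c_1(a)\ge a_0+a_2+a_3,\qquad
c_2(a)\ge\frac{a_2+a_3}{2},\qquad
c_3(a)=\frac{(a_2-a_3)^2}{4}.
\end{equation}
The coordinate $a_1$ is absent from these bounds. This accounts for Raghunathan's exceptions.

\begin{proposition}\label{prop:bochner}
Let $\Lambda<\Spin_{7,1}(\R)$ be a torsion-free cocompact lattice and let $W$ be a finite-dimensional complex representation of $\Lambda$. There is a constant $C(W)\geq0$, equal to $0$ if $W$ is trivial, with the following property. If $c_p(a)>C(W)$, then
\[
H^p(\Lambda',V_a\otimes U\otimes W)=0
\]
for every finite-index subgroup $\Lambda'<\Lambda$ and every finite-dimensional unitary representation $U$ of $\Lambda'$.
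\end{proposition}

We first establish an algebraic estimate. Write $\mathfrak{so}_{7,1}=\mathfrak{so}_7\oplus\mathfrak p$. In terms of elementary matrices $e_{ij}$, the elements $X_i=e_{0i}+e_{i0}$, $1\le i\le7$, form an orthonormal basis of $\mathfrak p$ for the metric of curvature $-1$. We put $Y_{ij}=[X_i,X_j]=e_{ij}-e_{ji}$. Let $r$ denote the action of the Lie algebra on $V_a$. Choose a Hermitian product on $V_a$ that is invariant under the compact form $\mathfrak{so}_7\oplus\sqrt{-1}\,\mathfrak p$. Then the operators $r_i=r(X_i)$ are self-adjoint.

Let $\varepsilon_i$ be exterior multiplication on $\bigwedge\mathfrak p^*$ by the $i$th dual basis vector, and let $\iota_i$ be its adjoint, so that $\varepsilon_i\iota_j+\iota_j\varepsilon_i=\delta_{ij}$. On $\bigwedge\mathfrak p^*\otimes V_a$ consider
\[
T=\sum_i\varepsilon_i\otimes r_i,\qquad T^*=\sum_i\iota_i\otimes r_i .
\]

\begin{proposition}\label{prop:algebraic}
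On $\bigwedge^p\mathfrak p^*\otimes V_a$ we have $TT^*+T^*T\ge c_p(a)$.
\end{proposition}

\begin{proof}
Expanding the products gives
\begin{equation}\label{eq:expand}
TT^*+T^*T=\sum_i 1\otimes r_i^2+\sum_{i<j}(\varepsilon_i\iota_j-\varepsilon_j\iota_i)\otimes r(Y_{ij}).
\end{equation}
Here $\varepsilon_i\iota_j-\varepsilon_j\iota_i$ is the action of $Y_{ij}$ on $\bigwedge^p\mathfrak p^*$. The $\mathfrak{so}_7$-modules $\bigwedge^p\mathfrak p^*$ and $\bigwedge^{7-p}\mathfrak p^*$ are isomorphic, so we may assume that $p\le3$. The complexification of $\bigwedge^p\mathfrak p^*$ is then irreducible. Its highest weight $\omega\in\mathbb Z^3$ has its first $p$ entries equal to $1$ and the others equal to $0$.

The Casimir element $-\sum_{i<j}Y_{ij}^2$ of $\mathfrak{so}_7$ acts on the irreducible module $F_\nu$ of highest weight $\nu=(\nu_1,\nu_2,\nu_3)$ by the scalar
\[
q(\nu)=\sum_{m=1}^3\nu_m(\nu_m+7-2m).
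\]
The Casimir element $\sum_iX_i^2-\sum_{i<j}Y_{ij}^2$ of $\mathfrak{so}_{7,1}$ acts on $V_a$ by
\[
Q=\sum_{m=1}^4\lambda_m(\lambda_m+8-2m).
\]
By the classical branching rule \cite[\S8.1]{GW}, $V_a$ is a direct sum of modules $F_\nu$ with
\[
\lambda_1\ge\nu_1\ge\lambda_2\ge\nu_2\ge\lambda_3\ge\nu_3\ge|\lambda_4| .
\]
On an irreducible summand $F_\mu\subset F_\omega\otimes F_\nu$, the first sum in \eqref{eq:expand} acts by $Q-q(\nu)$, and the second acts by
\[
-\tfrac12\bigl(q(\mu)-q(\nu)-q(\omega)\bigr).
\]
Now $\nu+\omega-\mu$ is a sum of positive roots, and both $\mu$ and $\nu+\omega$ are dominant. Hence
\[
q(\mu)\le q(\nu+\omega)=q(\nu)+q(\omega)+2(\nu_1+\dots+\nu_p).
\]
The eigenvalue of \eqref{eq:expand} on $F_\mu$ is therefore at least $Q-q(\nu)-(\nu_1+\dots+\nu_p)$. This expression decreases in each variable $\nu_m\ge0$, and $\nu_m\le\lambda_m$. Its value at $\nu=(\lambda_1,\lambda_2,\lambda_3)$ is
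\[
\lambda_1+\lambda_2+\lambda_3+\lambda_4^2-(\lambda_1+\dots+\lambda_p)=c_p(a).\qedhere
\]
\end{proof}

\subsubsection*{Proof of Proposition~\ref{prop:bochner}}
Choose a Hermitian metric on the flat bundle over $\Lambda\backslash\HH^7$ associated with $W$. Its flat connection can be written as $\nabla^W+A$, where $\nabla^W$ is a metric connection and $A$ is an endomorphism-valued $1$-form. Let $S$ be exterior multiplication by $A$. By compactness the pointwise operator norm of $S$ has a finite maximum $s$. Put $C(W)=2s^2$. If $W$ is trivial we use a constant metric, so that $s=0$. The norm of $S$ is unchanged when we pull back to a finite cover or tensor with another Hermitian bundle.

Let $M'=\Lambda'\backslash\HH^7$ and $K=\Spin_7(\R)$. The map $(gK,v)\mapsto[g,g^{-1}v]$ identifies the flat bundle over $M'$ associated with $V_a$ with
\[
\bigl(\Lambda'\backslash\Spin_{7,1}(\R)\bigr)\times_KV_a .
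\]
The latter bundle has a Hermitian metric and a canonical metric connection. The flat connection is the sum of this connection and the $1$-form $X\mapsto r(X)$, $X\in\mathfrak p$.

Let $\nabla$ be the tensor product of the canonical connection, the flat unitary connection of $U$, and $\nabla^W$. Write $d_\nabla$ for its exterior covariant derivative. The flat differential on forms with values in $V_a\otimes U\otimes W$ is then
\[
d=D+S,\qquad\text{where } D=d_\nabla+T .
\]
The operator $T$ is $K$-invariant and hence parallel. In an orthonormal frame that is parallel at a given point, $d_\nabla=\sum\varepsilon_i\nabla_i$ and $d_\nabla^*=-\sum\iota_i\nabla_i$ at that point. The anticommutation relations give
\[
d_\nabla T^*+T^*d_\nabla=\sum_ir_i\nabla_i,\qquad
d_\nabla^*T+Td_\nabla^*=-\sum_ir_i\nabla_i .
\]
These terms cancel, and we obtain the Matsushima--Murakami formula
\[
DD^*+D^*D=(d_\nabla d_\nabla^*+d_\nabla^*d_\nabla)+(TT^*+T^*T).
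\]
Notice that flatness of $\nabla^W$ was not needed. By Proposition~\ref{prop:algebraic}, every smooth $p$-form $\eta$ satisfies
\[
\|D\eta\|^2+\|D^*\eta\|^2\ge c_p(a)\|\eta\|^2
\]
in the $L^2$-norm on $M'$.

Since $M'$ is closed and aspherical, Hodge theory identifies $H^p(\Lambda',V_a\otimes U\otimes W)$ with the space of $p$-forms such that $d\eta=0$ and $d^*\eta=0$. Such a form satisfies $D\eta=-S\eta$ and $D^*\eta=-S^*\eta$. Hence $c_p(a)\|\eta\|^2\le2s^2\|\eta\|^2$, which forces $\eta=0$ when $c_p(a)>C(W)$. \qed

\section{Proof of Theorem~\ref{vanishing}}

We prove a statement about all algebraic representations of $\mathbf H$. It makes no congruence assumption on $\Lambda$.

\begin{theorem}\label{general}
Let $\Lambda<\mathbf H(\Q)$ be a torsion-free arithmetic subgroup, and let $E=\bigotimes_\tau V_{a^\tau}$ be an irreducible algebraic representation of $\mathbf H(\C)$.
\begin{enumerate}
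\item[\textnormal{(i)}] If $H^p(\Lambda,E)\ne0$ for some $p\in\{0,1,6,7\}$, then $E$ is trivial.
\item[\textnormal{(ii)}] If $H^p(\Lambda,E)\ne0$ for some $p\in\{2,5\}$, then $a^\tau_1=a^\tau_2=a^\tau_3=0$ for all $\tau$.
\item[\textnormal{(iii)}] If $H^p(\Lambda,E)\ne0$ for some $p\in\{3,4\}$, then $a^\tau_1=a^\tau_2=a^\tau_3$ for all $\tau$.
\item[\textnormal{(iv)}] Given a finite-dimensional complex representation $W$ of $\Lambda$, only finitely many $E$ satisfy $H^1(\Lambda',E\otimes W)\neq0$ for some finite-index subgroup $\Lambda'<\Lambda$.
\end{enumerate}
\end{theorem}

\begin{proof}
For each of the $6d$ choices of $\tau$ and $(i,j,l)$, fix an automorphism $\sigma$ as in Proposition~\ref{prop:permute}. These automorphisms do not depend on $E$. Given $W$, let $C$ be the largest of the corresponding constants $C(W^\sigma)$ from Proposition~\ref{prop:bochner}.

Suppose that $H^p(\Lambda',E\otimes W)\ne0$. By \eqref{eq:galois}, $H^p(\Lambda',E^\sigma\otimes W^\sigma)\ne0$ for each of our automorphisms. As a representation of $\Lambda'$ we have $E^\sigma=V_b\otimes U$, where $b=(a_0^\tau,a_i^\tau,a_j^\tau,a_l^\tau)$ and $U$ is unitary. Proposition~\ref{prop:bochner} now gives
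\begin{equation}\label{eq:key}
c_p(a_0^\tau,a_i^\tau,a_j^\tau,a_l^\tau)\le C
\qquad\text{for all $\tau$ and all permutations $(i,j,l)$.}
\end{equation}

For $p\in\{0,1,6,7\}$, the bounds \eqref{eq:gaps} turn \eqref{eq:key} into $a_0^\tau+a_j^\tau+a_l^\tau\le C$ for every pair of distinct outer nodes $j,l$. Thus all the coordinates of all the $a^\tau$ are at most $C$. This proves (iv).

Now let $W$ be trivial, so that $C=0$. The same inequality proves (i). For $p\in\{2,5\}$ we obtain $a_j^\tau+a_l^\tau=0$ for every pair $j,l$, which is (ii). For $p\in\{3,4\}$ we obtain $a_j^\tau=a_l^\tau$ for every pair, which is (iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{vanishing}]
Choose $\Lambda$ as in Section~\ref{sec:reps} and identify it with its image in $\Gamma$. Through $\pi$, the representation $V$ becomes a representation $E$ as in \eqref{eq:tensor}, with $a^\tau=0$ for $\tau\ne\mathrm{id}$. Its highest weight is fixed by triality exactly when $a_1^{\mathrm{id}}=a_2^{\mathrm{id}}=a_3^{\mathrm{id}}$. In characteristic zero, restriction to a finite-index subgroup is injective on cohomology. Restricting from $\Gamma$ to $\Lambda$, we deduce (i) and (ii) from the first three parts of Theorem~\ref{general}. Restricting from $\Gamma'$ to $\Gamma'\cap\Lambda$, we deduce (iii) from its last part.
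\end{proof}

\section{Proof of Theorem~\ref{main}}

The centraliser $Z$ may contribute to the first cohomology, so Weil's rigidity criterion does not apply directly. We run his argument in the directions transverse to $Z$.

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\rho\colon\PSO\to L$ be a continuous homomorphism. Since $\PSO$ is connected and semisimple, the Lie algebra of $L$ splits under $\mathrm{Ad}\circ\rho$ as $\mathfrak l=\mathfrak z\oplus\mathfrak m$. Here $\mathfrak z$ is the space of invariant vectors, which is the Lie algebra of $Z$, and $\mathfrak m\otimes\C$ is a sum of nontrivial irreducible representations. By Theorem~\ref{vanishing}(i),
\[
H^1(\Gamma,\mathfrak m)=0 .
\]

Fix a finite presentation $\Gamma=\langle s_1,\dots,s_e\mid w_1,\dots,w_f\rangle$. For small $u=(u_i)\in\mathfrak l^e$, define a homomorphism $\rho_u$ on the free group by $\rho_u(s_i)=\exp(u_i)\rho(s_i)$, and put
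\[
R(u)=\bigl(\log\rho_u(w_1),\dots,\log\rho_u(w_f)\bigr)\in\mathfrak l^f .
\]
The homomorphisms $\Gamma\to L$ near $\rho|_\Gamma$ are the $\rho_u$ with $R(u)=0$. The derivative $dR_0$ respects the splitting $\mathfrak z\oplus\mathfrak m$. Its kernel is the space of $1$-cocycles of $\Gamma$ in $\mathfrak l$, recorded by their values on the generators. Hence $\ker dR_0\cap\mathfrak m^e$ is the space of coboundaries
\[
B=\bigl\{(X-\mathrm{Ad}\,\rho(s_i)X)_i : X\in\mathfrak m\bigr\}.
\]
Choose a complement $N$ to $B$ in $\mathfrak m^e$. Then $dR_0$ is injective on $N$.

Consider the map that sends a small triple $(X,x,y)\in\mathfrak m\times\mathfrak z^e\times N$ to the parameter $u$ of the conjugate $\exp(X)\rho_{x+y}\exp(-X)$. Its derivative at the origin has image $B+\mathfrak z^e+N=\mathfrak l^e$. By the submersion theorem, every homomorphism $\Gamma\to L$ close to $\rho|_\Gamma$ is conjugate, by an element close to the identity, to some $\rho_{x+y}$ with $x\in\mathfrak z^e$ and $y\in N$ small and with $R(x+y)=0$.

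Let $F(x,y)$ be the $\mathfrak m^f$-component of $R(x+y)$. The elements $\exp(x_i)$ lie in $Z$ and commute with $\rho(\Gamma)$, so
\begin{equation}\label{eq:central}
\rho_x(w_j)=w_j(\exp x_1,\dots,\exp x_e)\in Z .
\end{equation}
Thus $F(x,0)=0$ for all small $x$. On the other hand, the derivative of $F$ in $y$ is injective at the origin. It follows that there is $\kappa>0$ with $|F(x,y)|\ge\kappa|y|$ near the origin. So $R(x+y)=0$ forces $y=0$.

Now \eqref{eq:central} shows that $s_i\mapsto\exp(x_i)$ defines a homomorphism $z\colon\Gamma\to Z$. We have $\rho_x(\gamma)=\rho(\gamma)z(\gamma)$ for all $\gamma\in\Gamma$, so $\rho_x$ is standard.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
The group $\pi_1(M')$ is a trialitarian lattice. The representation $\R^{7,1}$ of $\PSO$ is absolutely irreducible, so by Schur's lemma the centraliser $Z$ is finite in each of the four groups listed. Hence $\mathfrak z=0$, and the preceding proof shows that every representation near the holonomy is conjugate to it by an element near the identity. The statement on geometric structures follows from the Ehresmann--Thurston principle \cite[I.1.7]{CEG}, by which sufficiently close structures on a closed manifold that have the same holonomy are isotopic.
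\end{proof}

\begin{thebibliography}{99}

\bibitem{BC13} N.~Bergeron and L.~Clozel, \emph{Quelques cons\'equences des travaux d'Arthur pour la topologie des vari\'et\'es hyperboliques}, Invent. Math., 192 (2013), pp.~505--532.

\bibitem{BC17} N.~Bergeron and L.~Clozel, \emph{Sur la cohomologie des vari\'et\'es hyperboliques de dimension $7$ trialitaires}, Israel J. Math., 222 (2017), pp.~333--400.

\bibitem{BHW} N.~Bergeron, F.~Haglund, and D.~T. Wise, \emph{Hyperplane sections in arithmetic hyperbolic manifolds}, J. Lond. Math. Soc. (2), 83 (2011), pp.~431--448.

\bibitem{BSS} N.~Bogachev, L.~Slavich, and H.~Sun, \emph{Arithmetic trialitarian hyperbolic lattices are not LERF}, arXiv:2310.20611.

\bibitem{CEG} R.~D. Canary, D.~B.~A. Epstein, and P.~Green, \emph{Notes on notes of Thurston}, in Analytical and geometric aspects of hyperbolic space, London Math. Soc. Lecture Note Ser. 111, 1987, pp.~3--92.

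\bibitem{Clo} L.~Clozel, \emph{Motifs et formes automorphes: applications du principe de fonctorialit\'e}, in Automorphic forms, Shimura varieties, and $L$-functions, Vol.~I, Academic Press, 1990, pp.~77--159.

\bibitem{GW} R.~Goodman and N.~R. Wallach, \emph{Symmetry, representations, and invariants}, Graduate Texts in Mathematics 255, Springer, 2009.

\bibitem{JM} D.~Johnson and J.~J. Millson, \emph{Deformation spaces associated to compact hyperbolic manifolds}, in Discrete groups in geometry and analysis, Progr. Math. 67, Birkh\"auser, 1987, pp.~48--106.

\bibitem{MM} Y.~Matsushima and S.~Murakami, \emph{On vector bundle valued harmonic forms and automorphic forms on symmetric Riemannian manifolds}, Ann. of Math. (2), 78 (1963), pp.~365--416.

\bibitem{Mil} J.~J. Millson, \emph{A remark on Raghunathan's vanishing theorem}, Topology, 24 (1985), pp.~495--498.

\bibitem{Rag} M.~S. Raghunathan, \emph{On the first cohomology of discrete subgroups of semisimple Lie groups}, Amer. J. Math., 87 (1965), pp.~103--139.

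\bibitem{Tits} J.~Tits, \emph{Classification of algebraic semisimple groups}, in Algebraic groups and discontinuous subgroups, Proc. Sympos. Pure Math. 9, Amer. Math. Soc., 1966, pp.~33--62.

\bibitem{VZ} D.~A. Vogan and G.~J. Zuckerman, \emph{Unitary representations with non-zero cohomology}, Compositio Math., 53 (1984), pp.~51--90.

\bibitem{Weil} A.~Weil, \emph{Remarks on the cohomology of groups}, Ann. of Math. (2), 80 (1964), pp.~149--157.

\end{thebibliography}

\end{document}
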